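\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb Z}_{\geq 0}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\title{Quadratic Gr\"obner bases of nested configurations with large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aoki, Hibi, Ohsugi and Takemura proved that a nested configuration has a quadratic Gr\"obner basis when its outer and inner configurations do. We remove the hypothesis on the inner configurations, at the price of a lower bound on exponents which is vacuous in their case, and we also obtain squarefree quadratic initial ideals. As applications, we answer a question of Shibuta on Veronese subrings and show that every sufficiently large dilation of a lattice polytope has a regular unimodular flag triangulation. In fixed dimension, the threshold for the dilation factor is polynomial in the volume.
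\end{abstract}

\section{Introduction}

Fix a field $K$. By a \emph{configuration} we mean a finite nonempty set $A$ of monomials in $K[t_1,\ldots,t_d]$, all of weight one for some nonnegative weighting of the variables. We often identify a monomial with its exponent vector. The \emph{toric ideal} $I_A\subset K[y_\alpha:\alpha\in A]$ is the ideal of relations among the generators of $K[A]$. A quadratic Gr\"obner basis of $I_A$ makes $K[A]$ Koszul, and a squarefree initial ideal makes it normal. An initial ideal with both properties corresponds to a regular unimodular flag triangulation \cite[Chapter 8]{Stu}.

Given further configurations $B_1,\ldots,B_d$ in pairwise disjoint sets of variables, the \emph{nested configuration} is
$$
A(B_1,\ldots,B_d)=\{m_1\cdots m_r \mid t_{i_1}\cdots t_{i_r}\in A,\ m_k\in B_{i_k}\}.
$$
Aoki, Hibi, Ohsugi and Takemura \cite[Theorem 3.6]{AHOT} showed that its toric ideal has a quadratic Gr\"obner basis if all of $I_A,I_{B_1},\ldots,I_{B_d}$ do. Ohsugi and Hibi \cite{OH} proved that nesting preserves any degree bound $\delta\geq2$ for Gr\"obner bases, as well as the existence of a squarefree initial ideal. Shibuta \cite{Shi2} extended this to contraction ideals. These general theorems need quadratic input to give a quadratic basis. In the Veronese case $A=\{t_1^c\}$ with $c$ large, quadratic input is not needed \cite{ERT,Shi1}, but the initial ideals constructed there are not squarefree.

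For a monomial ideal $J\subset K[z_1,\ldots,z_\lambda]$, let $\kappa_j$ be the largest exponent of $z_j$ in a minimal generator of $J$ of degree at least three, with $\kappa_j=0$ if there is no such generator. Put
$$
e(J)=\max\Bigl\{\deg M \Bigm| M\notin J \text{ is a monomial dividing } \prod_j z_j^{\lceil \kappa_j/2\rceil}\Bigr\}.
$$
Then $e(J)=0$ if $J$ is quadratic, and $e(J)\leq\dim K[{\bf z}]/J$ if $J$ is squarefree. Our first result is the following.

\bigskip
\noindent
{\bf Theorem \ref{main1}} (quadratic case){\bf .}
{\it Let $J_i$ be any initial ideal of $I_{B_i}$, and suppose that every nonzero exponent of $t_i$ in $A$ is at least $e(J_i)$, for $1\leq i\leq d$. Then $I_{A(B_1,\ldots,B_d)}$ has a quadratic Gr\"obner basis if and only if $I_A$ does. If all $J_i$ are squarefree, the same equivalence holds for squarefree quadratic initial ideals.}
\bigskip

When all $J_i$ are quadratic, the condition on exponents is empty and we recover the existence theorem of \cite{AHOT}. For $A=\{t_1^c\}$, the threshold $e(J)$ never exceeds the threshold $\lambda(\kappa+1)/2$ of \cite{Shi1}, where $\kappa$ is the largest exponent in a minimal generator of $J$. It is exact in an infinite family (Example \ref{sharp}). The closing remark of \cite{Shi1} asks whether a squarefree initial ideal gives squarefree quadratic initial ideals for high Veronese subrings. Corollary \ref{veronese} shows that it does, for every homogeneous ideal.

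Our second result obtains squarefreeness without any assumption on the initial ideals of the $I_{B_i}$. For positive integers $n$ and $V$, put
$$
c(n,V)=(4n+1)^{2\lfloor 4(n+1)\ln V\rfloor+2}\ \leq\ (4n+1)^2\,V^{8(n+1)\ln(4n+1)}.
$$

\noindent
{\bf Theorem \ref{main2}} (normal case){\bf .}
{\it Let $K[B_i]$ be normal of dimension $n_i$ and multiplicity $V_i$, and suppose that every nonzero exponent of $t_i$ in $A$ is at least $c(n_i,V_i)$. Then $I_{A(B_1,\ldots,B_d)}$ has a squarefree quadratic initial ideal if and only if $I_A$ does.}

\bigskip
\noindent
{\bf Corollary \ref{dilation}.}
{\it If $P$ is a lattice polytope of dimension $n-1$ and normalized volume $V$, then $cP$ has a regular unimodular flag triangulation for every integer $c\geq c(n,V)$.}
\bigskip

The toric ring of $cP$ is known to be Koszul for $c\geq\dim P$ \cite{BGT}. Knudsen, Mumford and Waterman \cite{KKMS} proved that some dilation of $P$ has a regular unimodular triangulation, and Haase, Paffenholz, Piechnik and Santos \cite{HPPS} found such a dilation factor of doubly exponential size. Liu \cite{Liu} proved that all large dilations have unimodular triangulations. He remarks without proof that they can be made regular, and expects his method to give a doubly exponential threshold. None of these three theorems gives flag triangulations. We do not settle whether the threshold can be made independent of $V$.

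Section 2 gives a motivating example. Theorems \ref{main1} and \ref{main2} are proved in Sections 3 and 4, respectively.

\section{Motivation from statistics}

Nested configurations describe selection in two stages \cite[Section 2]{AHOT}, and generators of their toric ideals serve as moves for the conditional tests of \cite{DS}. Even a small second stage can require cubic moves.

Suppose that there are three panels of three products each. A participant picks two panels and ranks the products of each chosen panel on two occasions. For each participant we record how often each product received each rank. The log-linear model with one parameter for each pair of a product and a rank is given by $A(B_1,B_2,B_3)$, where
$$
A=\{t_1^2t_2^2,\ t_1^2t_3^2,\ t_2^2t_3^2\},\qquad
B_i=\bigl\{u^{(i)}_{1\sigma(1)}u^{(i)}_{2\sigma(2)}u^{(i)}_{3\sigma(3)}\bigm|\sigma\in\mathfrak S_3\bigr\}.
$$
Here $I_A=0$ and $I_{B_i}=\langle z_1z_2z_3-z_4z_5z_6\rangle$. The theorem of \cite{AHOT} does not apply, and the general bounds of \cite{OH,Shi2} give degree three. Since $e(\langle z_1z_2z_3\rangle)=2$, Theorem \ref{main1} gives a squarefree quadratic initial ideal. For a single panel, that is, for multiples of the $3\times3$ Birkhoff polytope, a quadratic basis was found in \cite[Section 3]{OH} by a separate argument.

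\section{Nested configurations with large exponents}

We shall factor each standard monomial so that two of the factors already detect every minimal generator of large degree. The use of two factors for this purpose comes from \cite{Shi1}. To retain squarefreeness, we split each factor into a head and a tail. The heads form a decreasing chain. The tails are arranged as in \cite{AHOT,OH}, by a block rule together with the sorting of \cite[Chapter 14]{Stu}.

Let $Z=Z_1\sqcup\cdots\sqcup Z_d$ be a finite set of \emph{letters}, each $Z_i$ being partitioned into \emph{colors}. Number the letters $1,2,\ldots$ so that each color is an interval. A \emph{word} is a vector $w\in\NN^Z$. We write $w(U)=\sum_{j\in U}w_j$ and $\|w\|=w(Z)$. The \emph{size} $|w|$ is the vector of the sums of $w$ over the colors. Inequalities and minima of vectors are taken coordinatewise. We also put
$$
q(w)=\sum_{I\text{ an interval}}w(I)^2 .
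$$

Let $J_i\subset K[z_j:j\in Z_i]$ be proper monomial ideals. A word $w$ is \emph{standard} if ${\bf z}^w$ is divisible by no generator of any $J_i$. For $j\in Z_i$ put $b_j=\lceil\kappa_j/2\rceil$, with $\kappa_j$ computed from $J_i$. Suppose that each $\alpha\in A$ is assigned a size $s(\alpha)$ such that
\begin{itemize}
\item[$(*)$] if $\alpha_i=0$, then $s(\alpha)$ vanishes on the colors of $Z_i$; if $\alpha_i>0$, then $|w|\leq s(\alpha)$ for every standard word $w\leq b$ supported on $Z_i$.
\end{itemize}

A \emph{piece} is a pair $(\alpha,w)$, where $\alpha\in A$ and $w$ is a standard word of size $s(\alpha)$. It is \emph{active} at the letters of $Z_i$ if $\alpha_i>0$. Its \emph{head} is $h=\min(w,b)$, its \emph{tail} is $v=w-h$, and its \emph{type} is $(\alpha,h)$. Choose an injection $\rho:A\to\ZZ$. Order the types by increasing $\rho(\alpha)$, then by decreasing $\|h\|$, and then arbitrarily. Let $\nu(\alpha,h)$ be the position of a type in this order.

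Let $K[{\bf x}]$ have one variable for each piece, and define homomorphisms by
$$
\varphi_0(x_{\alpha,w})=y_\alpha,\qquad \varphi(x_{\alpha,w})={\bf z}^w .
$$
Consider a product $x_{\alpha,w}x_{\alpha',w'}$, with heads $h,h'$ and tails $v,v'$, written so that $\nu(\alpha,h)\leq\nu(\alpha',h')$. A letter is \emph{shared} if both pieces are active at it. The product is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] The word $w+w'$ is standard.
\item[(G2)] For each shared letter $j$, we have $w'_j>0\Rightarrow w_j\geq b_j$ and $w_j>b_j\Rightarrow w'_j\geq b_j$.
\item[(G3)] If the types differ, then $j\leq j'$ whenever $j,j'$ have the same color and $v_j,v'_{j'}>0$. If the types agree, then $v(I)$ and $v'(I)$ differ by at most one for every interval $I$.
\end{itemize}
For equal types these conditions are symmetric in the two pieces. A monomial of $K[{\bf x}]$ is \emph{layered} if all its quadratic divisors are good.

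Let $\prec$ be a monomial order which compares first the degree and then, successively, the weights given on variables by
$$
\omega_1=-\|h\|,\quad \omega_2=\rho(\alpha)\|h\|,\quad \omega_3=-\|h\|^2,\quad
\omega_4=-\nu(\alpha,h)\sum_j jv_j,\quad \omega_5=q(v).
$$

\begin{Lemma}\label{layer}
Let $X$ be a monomial of $K[{\bf x}]$, and write $\varphi(X)={\bf z}^u$.
\begin{enumerate}
\item[{\em (a)}] If $X$ is layered, then $u$ is standard.
\item[{\em (b)}] A layered monomial $X$ is determined by $\varphi_0(X)$ and $u$.
\item[{\em (c)}] If $X$ is quadratic and not good, and $u$ is standard, then some monomial $X'\prec X$ has the same images under $\varphi_0$ and $\varphi$.
\item[{\em (d)}] If all $J_i$ are squarefree, then the square of every variable is good.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $X$ be layered, and list its pieces in order of type. Fix a letter $j$, and let $w^1,\ldots,w^r$ be the words of the pieces active at $j$. By (G2), either all $w^l_j$ are at least $b_j$, or they form a sequence $(b_j,\ldots,b_j,g,0,\ldots,0)$ with $g<b_j$. In both cases their heads satisfy
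\begin{equation}\label{heads}
h^1_j+\cdots+h^l_j=\min(u_j,lb_j)\qquad(1\leq l\leq r).
\end{equation}

(a) Suppose that a minimal generator ${\bf z}^g$ of $J_i$ divides ${\bf z}^u$. If its degree is at most two, then $g$ is bounded by the sum of the words of at most two pieces. Otherwise $g\leq\min(u,2b)$. By \eqref{heads}, $g$ is then bounded by the sum of the first two words active on $Z_i$, or by the only such word. In each case this contradicts (G1) or the standardness of a piece.

(b) The monomial $\varphi_0(X)$ determines the sequence of labels $\alpha$. Formula \eqref{heads} then determines the heads, hence the types, the size of each tail and the sum of all tails. By (G3), the tail letters of each color are distributed among the types in increasing order. Thus the sum of the tails of each type is determined.

Consider two tails of the same type. The differences of their partial sums, including the empty one, are integers any two of which differ by at most one. So they all lie in $\{0,1\}$ or all lie in $\{0,-1\}$. The $r$ tails of a given type can therefore be listed so that each partial sum increases weakly along the list, and by at most one in total. If the sum of these tails has partial sum $p$ at some letter, the $l$th tail has partial sum $\lfloor(p+l-1)/r\rfloor$ there. This determines $X$.

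(c) Let $X=x_{\alpha,w}x_{\alpha',w'}$, written in order of type, be $\prec$-minimal with its images, and let $u$ be standard. We show that $X$ is good. Every splitting of $u$ into words of sizes $s(\alpha)$ and $s(\alpha')$ gives two pieces, and all splittings agree on the letters that are not shared.

On the shared letters put $g=\min(u,b)$ and $g'=\min(u,2b)-g$. The heads of every splitting satisfy $h\leq g$ and $h+h'\leq g+g'$ on these letters. Both $g$ and $g'$ are standard and at most $b$. By $(*)$ they can be completed to a splitting $\widetilde X$, whose heads on the shared letters are then $g$ and $g'$. Comparing $\omega_1$ on $X$ and $\widetilde X$ gives $h+h'=g+g'$ there. Suppose that $h\neq g$ there. Passing to $\widetilde X$ increases $\|h\|$ and decreases $\|h'\|$ by the same amount. If $\alpha\neq\alpha'$, this lowers $\omega_2$. If $\alpha=\alpha'$, it preserves $\omega_2$ and lowers $\omega_3$, because $\|h\|\geq\|h'\|$. Hence $h=g$ and $h'=g'$ on the shared letters, which gives (G2).

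By (G2), a shared letter $j$ occurring in either tail has $h_j=h'_j=b_j$. So any redistribution of the tails which preserves their sizes also preserves both types. If the types differ and a pair $j>j'$ violates (G3), exchanging these two letters lowers $\omega_4$. If the types agree, list the letters of $v+v'$ in increasing order and deal them alternately to the two tails. This preserves the sizes and $\omega_4$. It splits every interval sum as evenly as possible, so it lowers $\omega_5$ unless (G3) already holds.

(d) In this case $b_j\leq1$ for all $j$, and $2w$ is standard whenever $w$ is. Conditions (G1)--(G3) follow.
\end{proof}

For use in Section 4, we allow inner semigroups that are not generated in degree one. Let $S_i=\bigsqcup_{c\geq0}S_{i,c}$ be a graded affine semigroup with $S_{i,0}=\{0\}$ and $S_{i,1}\ne\emptyset$, and consider the point configuration
$$
{\cal N}=\{(\alpha;g_1,\ldots,g_d)\mid \alpha\in A,\ g_i\in S_{i,\alpha_i}\}.
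$$
If $S_i$ is generated by $B_i$, then ${\cal N}$ has the same toric ideal as $A(B_1,\ldots,B_d)$, since $\alpha_i=\deg g_i$. Let $E_i$ be the set of nonzero exponents of $t_i$ in $A$.

A \emph{model} of $S_i$ for $E_i$ consists of a colored set $Z_i$, a homomorphism $\pi_i:\NN^{Z_i}\to S_i$, sizes $s_i(c)$ for $c\in E_i$, and an initial ideal
$$
J_i=\ini_{<_i}\bigl\langle {\bf z}^w-{\bf z}^{w'}\bigm| |w|=|w'|,\ \pi_i(w)=\pi_i(w')\bigr\rangle,
$$
subject to two conditions:
\begin{itemize}
\item[(M1)] for all $c_1,\ldots,c_k\in E_i$, the words of size $s_i(c_1)+\cdots+s_i(c_k)$ are mapped onto $S_{i,c_1+\cdots+c_k}$;
\item[(M2)] $|w|\leq s_i(c)$ for all $c\in E_i$ and all standard words $w\leq b$ on $Z_i$.
\end{itemize}
The function $s_i$ need not be additive. Among the words with a given size and a given image, exactly one is standard, namely the smallest.

\begin{Lemma}\label{model}
Suppose that each $S_i$ has a model for $E_i$, and that $\ini_{<_0}(I_A)$ is generated in degree at most $\delta$, where $\delta\geq2$. Then $I_{\cal N}$ has an initial ideal generated in degree at most $\delta$. It is squarefree if $\ini_{<_0}(I_A)$ and all $J_i$ are squarefree.
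\end{Lemma}

\begin{proof}
Put $s_i(0)=0$ and $s(\alpha)=(s_1(\alpha_1),\ldots,s_d(\alpha_d))$. Then $(*)$ holds by (M2), and the pieces correspond bijectively to the points of ${\cal N}$ by (M1). Order the monomials of $K[{\bf x}]$ by comparing their images under $\varphi_0$ using $<_0$, then the parts of their images under $\varphi$ using $<_1,\ldots,<_d$, and finally by $\prec$. We claim that $X\notin\ini(I_{\cal N})$ if and only if
\begin{equation}\label{normal}
X\text{ is layered and }\varphi_0(X)\notin\ini_{<_0}(I_A).
\end{equation}

Let $X\notin\ini(I_{\cal N})$, so that $X$ is the smallest monomial in its fiber. By (M1), any monomial congruent to $\varphi_0(X)$ modulo $I_A$ lifts to this fiber: choose a standard word with the required size and image, and cut it into pieces. Hence $\varphi_0(X)\notin\ini_{<_0}(I_A)$. Each quadratic divisor of $X$ is also smallest in its fiber. Its word is standard, since otherwise we could replace it by the standard word and cut that into pieces with the same labels. By Lemma \ref{layer}(c), the divisor is good. Thus \eqref{normal} holds.

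Two monomials in one fiber which satisfy \eqref{normal} have the same image under $\varphi_0$. Their words therefore have the same size and the same images in the $S_i$. These words are standard by Lemma \ref{layer}(a), hence equal, and the monomials coincide by Lemma \ref{layer}(b). This proves the claim.

Consequently $\ini(I_{\cal N})$ is generated by the quadratic monomials that are not good, together with the monomials $X$ for which $\varphi_0(X)$ is a minimal generator of $\ini_{<_0}(I_A)$. Such an $X$ has the same degree as $\varphi_0(X)$ and is squarefree if $\varphi_0(X)$ is. Lemma \ref{layer}(d) completes the proof.
\end{proof}

\begin{Theorem}\label{main1}
Let $J_i$ be an initial ideal of $I_{B_i}$, and suppose that every nonzero exponent of $t_i$ in $A$ is at least $e(J_i)$, for $1\leq i\leq d$. Let $\delta\geq2$. Then $I_{A(B_1,\ldots,B_d)}$ has an initial ideal generated in degree at most $\delta$ if and only if $I_A$ does. If all $J_i$ are squarefree, the same equivalence holds for squarefree initial ideals generated in degree at most $\delta$.
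\end{Theorem}

\begin{proof}
Take $Z_i=B_i$, with a single color, and $s_i(c)=c$. Condition (M1) is clear, and (M2) says that $c\geq e(J_i)$ for $c\in E_i$. Lemma \ref{model} gives the ``if'' statements.

For the converse we use an observation from \cite[Section 1]{OH}. Choose a vertex $m_i$ of $\conv(B_i)$ for each $i$. The monomials $\prod_i m_i^{\alpha_i}$ with $\alpha\in A$ form a copy of $A$, and they are precisely the elements of the nested configuration on a face of its convex hull. A fiber which contains a monomial in the variables of this face contains only such monomials. Hence every initial ideal of $I_{A(B_1,\ldots,B_d)}$ restricts to an initial ideal of $I_A$, whose minimal generators are among the original ones.
\end{proof}

\begin{Corollary}\label{veronese}
Let $I\subset K[{\bf z}]$ be a proper homogeneous ideal with initial ideal $J$, and let $c\geq\max(1,e(J))$. The defining ideal of the $c$th Veronese subring of $K[{\bf z}]/I$ has a quadratic initial ideal, which is squarefree if $J$ is. In the squarefree case, every positive $c\geq\dim K[{\bf z}]/I$ is allowed.
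\end{Corollary}

\begin{proof}
Use $A=\{t_1^c\}$, one color and size $c$. The pieces are the standard monomials of degree $c$, and they generate the Veronese subring. Order monomials by their images under $\varphi$ and then by $\prec$. Let $X$ be quadratic and not good. If $\varphi(X)\in J$, its normal form modulo $I$ is a combination of smaller standard monomials, each a product of two pieces. Otherwise Lemma \ref{layer}(c) applies. In both cases $X$ lies in the initial ideal. By Lemma \ref{layer}(a),(b), the layered monomials have linearly independent images in $K[{\bf z}]/I$. So these $X$ generate the initial ideal, and Lemma \ref{layer}(d) gives squarefreeness.
\end{proof}

If all monomials of degree $c$ are used as generators, as in \cite{Shi1}, an elimination order simply adds the redundant variables to the initial ideal.

\begin{Example}\label{sharp}
For $D\geq3$ let $B=\{u_1\cdots u_D,u_1^D,\ldots,u_D^D\}$, so that $\dim K[B]=D$ and $I_B=\langle z_0^D-z_1\cdots z_D\rangle$. We have $e(\langle z_0^D\rangle)=\lceil D/2\rceil$. Let $A=\{t_1^c\}$ with $2c<D$. The quadrics in $I_{A(B)}$ define the $c$th Veronese subring of $K[z_0,\ldots,z_D]$, which has dimension $D+1$. Hence they do not generate $I_{A(B)}$, and the threshold in Theorem \ref{main1} is exact for $B$. Since $I_B$ also has a squarefree initial ideal, the dimension bound in Corollary \ref{veronese} is optimal up to a factor of two.
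\end{Example}

\section{Nested configurations arising from lattice polytopes}

Let $\Lambda$ be a lattice of rank $n$ with a surjection $\deg:\Lambda\to\ZZ$. Let $P$ be a lattice polytope of dimension $n-1$ and normalized volume $V$ in the hyperplane $\deg=1$. For an integer $a\geq0$ put
$$
Q_a=\conv\bigl(aP\cup(a+1)P\bigr).
$$
We shall find a regular unimodular triangulation of some $Q_a$. It will give a model with two colors for the semigroup $\Lambda\cap\RR_{\geq0}P$.

Several ingredients come from earlier work. Reducing volumes by inserting a smaller polytope translated by a box point goes back to \cite{KKMS}; see also \cite{HPPS} and, in dimension three, \cite{SZ}. Treating two coprime dilations together is the strategy of \cite{Liu}. The use of a generic linear function to split a polytope into joins of generalized permutohedra is taken from Backman and Liu \cite{BL}. The construction below reduces all nonunimodular simplices at once, by a factor depending only on $n$, namely
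$$
\theta=1-\frac1{4(n+1)}.
$$

We first fix some terminology. For a polytope $G\subset\RR^Y$, where $Y$ is finite, let $W_G$ be the linear space parallel to its affine hull. If $S$ is a simplex and $W_S$ is rational, $\vol(S)$ denotes its normalized volume with respect to $W_S\cap\ZZ^Y$. The vertices need not be integral, and a point has volume one. A triangulation of a polytope is \emph{small} if, in every face of the polytope, all maximal simplices have $\vol\leq1$. A \emph{generalized permutohedron} is a polytope such that $W_G$ is spanned by roots $e_i-e_j$ for every face $G$. A height function on a finite set induces a subdivision by its lower convex hull. We use three standard facts.

\begin{itemize}
\item[(F1)] For $M\gg0$, the subdivision induced by $M\omega+\omega'$ is obtained from that of $\omega$ by subdividing each cell according to $\omega'$, using the points lifted to the corresponding lower face \cite[Section 2.3]{DRS}.
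\item[(F2)] Any set of roots generates the group of all integer points in its span. A polytope defined by fixing $x(Y)$ and bounding sums $x(U)$, where any two of the sets $U$ are nested or disjoint, is a generalized permutohedron. Indeed, each $W_G$ is defined by the vanishing of the sums over the blocks of a partition of $Y$.
\item[(F3)] Let $Y$ be totally ordered. If a polytope is defined by fixing $x(Y)\in\ZZ$ and by integer bounds on interval sums $x(I)$, then $q$ on its integer points induces a unimodular, hence small, triangulation. Indeed, interpolating each square in $q$ linearly between integers gives a convex function whose cells are the alcoves of the arrangement $x(I)\in\ZZ$. This is the sorting triangulation; compare \cite[Chapter 14]{Stu}.
\end{itemize}

\begin{Lemma}\label{collar}
Let $Q'\subset Q$ be nonempty generalized permutohedra. Let $\lambda_1,\ldots,\lambda_k$ be affine functions with integral linear parts, and let $0<f_i\leq\theta$. Assume that
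\begin{equation}\label{interp}
(1-\eps)Q+\eps Q'=\{x\in Q\mid\lambda_i(x)\geq\eps f_i\text{ for all }i\}\qquad(0\leq\eps\leq1).
\end{equation}
Put $G_i=Q\cap\{\lambda_i=0\}$ and $G_i'=Q'\cap\{\lambda_i=f_i\}$. Let $\omega$ be a height function on a finite set $X\subset\bigcup_iG_i$ which induces a small triangulation of each nonempty $G_i$. Let $\omega'$ be a height function on a finite set $X'\subset Q'$ which induces a triangulation of $Q'$ that is small on each nonempty $G_i'$.

For a generic linear function $\ell$ and $M\gg M'\gg0$, the heights $\omega$ on $X$ and $\omega'+M'\ell-M$ on $X'$ induce a triangulation of $Q$. Each of its maximal simplices either belongs to the given triangulation of $Q'$ or has $\vol\leq\theta$.
\end{Lemma}

\begin{proof}
We apply (F1) in three stages. First take heights $0$ on $X$ and $-1$ on $X'$. The function $\psi=\min(1,\lambda_1/f_1,\ldots,\lambda_k/f_k)$ is concave and nonnegative on $Q$. It equals $0$ exactly on $\bigcup G_i$ and $1$ exactly on $Q'$. If $\eps=\psi(x)=\lambda_i(x)/f_i$ lies in $(0,1)$, then \eqref{interp} gives $x=(1-\eps)y+\eps y'$ with $y\in Q$ and $y'\in Q'$, and necessarily $y\in G_i$ and $y'\in G_i'$. Thus $-\psi$ is the lower envelope of these heights. Every maximal cell other than $Q'$ is $\conv(G_i\cup G_i')$ for some $i$, with both faces nonempty.

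Next use heights $0$ on $X$ and $\ell$ on $X'$. They leave $Q'$ undivided. They divide $\conv(G_i\cup G_i')$ into maximal cells $\conv(G\cup G')$, where $G$ and $G'$ are nonempty faces of $G_i$ and $G_i'$. An affine function vanishes on $G$ and equals $\ell$ on $G'$, so $\ell$ vanishes on $W_G\cap W_{G'}$. As $\ell$ is generic, this intersection is zero. The cell is therefore the join of $G$ and $G'$, and $W_G\oplus W_{G'}$ is the kernel of the linear part of $\lambda_i$ on $W_Q$. By (F2), the integer points of this kernel form the group $(W_G\cap\ZZ^Y)\oplus(W_{G'}\cap\ZZ^Y)$.

Finally, $\omega$ and $\omega'$ triangulate this cell by the joins of maximal simplices $S\subset G$ and $S'\subset G'$. Such a join has volume $\vol(S)\vol(S')f_i/g$, where $g\geq1$ generates the image of $W_Q\cap\ZZ^Y$ under the linear part of $\lambda_i$. This is at most $\theta$.
\end{proof}

The same $\ell$, $M'$ and $M$ can be used for finitely many applications of the lemma at once.

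Now let $Y=Y_0\sqcup Y_1$ be divided into two colors. A subset $\sigma\subset Y$ is \emph{mixed} if it meets both. For such a $\sigma$ and positive integers $N_0,N_1$, define
$$
\Pi_\sigma(N_0,N_1)=\{x\in\RR_{\geq0}^\sigma\mid x(Y)=N_0+N_1+1,\ x(Y_0)\geq N_0,\ x(Y_1)\geq N_1\},
$$
where $\RR^\sigma\subset\RR^Y$ is the coordinate subspace. This is a generalized permutohedron of dimension $\#\sigma-1$.

\begin{Lemma}\label{core}
Let $0\neq m\in\RR^Y$ have support $F$, with $m_j\in[1-\theta,\theta]$ for $j\in F$. Suppose that $h_\gamma=m(Y_\gamma)$ is an integer smaller than $N_\gamma$ for $\gamma=0,1$. There is a height function on a finite subset of $(\ZZ^Y+\ZZ m)\cap\Pi_Y(N_0,N_1)$ with the following property. For every mixed $\sigma\supset F$, it induces a triangulation of $\Pi_\sigma(N_0,N_1)$ whose maximal simplices have $\vol\leq\theta$ and which is small on each face $x_j=0$, $j\in F$.
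\end{Lemma}

\begin{proof}
Choose $v\in F$. By symmetry we may assume that $v\in Y_0$. Put $U=Y_0\setminus\{v\}$. Since $h_0$ is an integer, $F$ meets $U$. Order $Y$ by listing $v$, then $U$, then $Y_1$. Write $s=x(U)$, $u=x(Y_0)$, $h=h_0$ and $N=N_0$.

Cut $\Pi_\sigma(N_0,N_1)$ into the \emph{tip} $s\leq h$ and the \emph{slices} $k\leq s\leq k+1$, for $h\leq k\leq N$. To each of these parts $R$ we attach the following pairs $(\lambda_i,f_i)$:
\begin{itemize}
\item $(x_j,m_j)$ for $j\in F$, in every case;
\item $(h-s,m_v)$, for the tip;
\item $(s-k,1-m_v)$ and $(k+1-s,m_v)$, for the $k$th slice.
\end{itemize}
Let $R_\eps\subset R$ be the set where $\lambda_i\geq\eps f_i$ for all $i$. It consists of the $x\in\RR^\sigma$ with $x\geq\eps m$, $x(Y)=N_0+N_1+1$ and $(s,u)\in D_\eps$, where $D_\eps$ is given by
$$
\begin{array}{lll}
\text{tip:}&\eps(h-m_v)\leq s\leq h-\eps m_v,& N\leq u\leq N+1;\\[2pt]
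k<N:&k+\eps(1-m_v)\leq s\leq k+1-\eps m_v,& N\leq u\leq N+1;\\[2pt]
k=N:&N+\eps(1-m_v)\leq s\leq u-\eps m_v,& u\leq N+1.
\end{array}
$$
In the first two cases a rectangle shrinks to a segment, and in the third a triangle shrinks to a point. In all cases $D_\eps=(1-\eps)D_0+\eps D_1$. A point of $D_\eps$ prescribes the sums $x(C)$ over the three nonempty blocks $C=\{v\}$, $U\cap\sigma$, $Y_1\cap\sigma$, and these sums satisfy $x(C)\geq\eps m(C)$.

We check that $R_\eps=(1-\eps)R+\eps R_1$. The inclusion $\supset$ is clear. Given $x\in R_\eps$, decompose $(s,u)$ into points of $D_0$ and $D_1$, and let $c_0\geq0$ and $c_1\geq m(C)$ be the sums which they prescribe on a block $C$. On $C$ we can write
$$
x-\eps m=\bigl((1-\eps)c_0+\eps(c_1-m(C))\bigr)\xi,\qquad \xi\geq0,\quad\xi(C)=1.
$$
Define $y=c_0\xi$ and $y'=m+(c_1-m(C))\xi$ on each block. Then $y\in R$, $y'\in R_1$ and $x=(1-\eps)y+\eps y'$.

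By (F2), $R$ and $R_1$ are generalized permutohedra. Fact (F3) applies to the faces $\lambda_i=0$ of $R$. It also applies to $R_1-m$, on which $s$ is the integer $0$ for the tip and $k+1-h$ for a slice. We may thus use Lemma \ref{collar}, with heights $q(x)$ on the integer points of the faces $\lambda_i=0$ and $q(x-m)$ on $(m+\ZZ^Y)\cap R_1$. Since $s$ is constant on $R_1$, we have $\dim R_1<\dim R$. Hence all maximal simplices obtained in $R$ have $\vol\leq\theta$.

The heights agree on the walls between adjacent parts, because $s$ is not an integer on $R_1$. With a common choice of $\ell,M',M$, the heights for $\sigma$ are the restrictions of those for $Y$. Adding a large multiple of $\sum_{k=h}^N|s-k|$ gives, by (F1), a single height function which induces all these triangulations. A face $x_j=0$ with $j\in F$ misses every $R_1$, so it is triangulated by alcoves.
\end{proof}

We write $\Vol$ for normalized volume with respect to $\Lambda$.

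\begin{Lemma}\label{step}
Suppose that $Q_a$ has a regular lattice triangulation $T$ whose maximal simplices have $\Vol\leq V'$. Put $a'=(4n+1)a+2n$. Then $Q_{a'}$ has a regular lattice triangulation whose maximal simplices have $\Vol\leq\max(1,\theta V')$.
\end{Lemma}

\begin{proof}
Let $Y_\gamma$ be the set of vertices of $T$ of degree $a+\gamma$, and identify the faces of $T$ with subsets of $Y=Y_0\sqcup Y_1$. A face has at most $n+1$ vertices, and at most $n$ of each color. For $\sigma\in T$ put
$$
\Lambda_\sigma=\Bigl\{x\in\RR^\sigma\Bigm|\sum_{v\in\sigma}x_vv\in\Lambda,\ x(Y)\in\ZZ\Bigr\}.
$$
This lattice contains $\ZZ^\sigma$ with index $\Vol(\sigma)$. Taking degrees shows that $x(Y_0)$ and $x(Y_1)$ are integers for $x\in\Lambda_\sigma$. For mixed $\sigma$, write $\Pi_\sigma=\Pi_\sigma(2n,2n)$.

\medskip
\noindent
{\bf Claim.} For every subcomplex $\Gamma\subset T$ there is a height function on a finite subset of $\bigcup_\sigma(\Pi_\sigma\cap\Lambda_\sigma)$, where $\sigma$ runs over the mixed faces of $\Gamma$, which induces a triangulation of each $\Pi_\sigma$. Its maximal simplices have $\vol\leq1$, and $\vol\leq\theta$ if $\sigma$ is not unimodular.
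\medskip

Such triangulations are automatically small. Indeed, a face of $\Pi_\sigma$ is either some $\Pi_\tau$ or one of the two facets $x(Y_0)=2n$ and $x(Y_0)=2n+1$ of some $\Pi_\tau$. Every point of $\Pi_\tau\cap\Lambda_\tau$ lies on one of these facets. So a maximal simplex of such a facet is the base of a maximal simplex of $\Pi_\tau$ of height one, which has the same normalized volume.

We prove the claim by induction on the number of faces of $\Gamma$. If they are all unimodular, use (F3), with an order in which the colors are intervals. Otherwise take a nonunimodular $\sigma_0\in\Gamma$. Choose a uniformly random element of $\Lambda_{\sigma_0}/\ZZ^{\sigma_0}$ and represent it by $m\in[0,1)^{\sigma_0}$. Each $m_j$ is uniformly distributed on $\{0,1/p,\ldots,(p-1)/p\}$ for some $p$ depending on $j$. It therefore lies in $(0,1-\theta)\cup(\theta,1)$ with probability less than $2(1-\theta)$. The probability that this happens for some $j$ is less than $2(n+1)(1-\theta)=1/2$, and the probability that $m=0$ is at most $1/2$. We can thus fix $m\neq0$ with all nonzero coordinates in $[1-\theta,\theta]$.

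Let $F$ be the support of $m$. Then $m\in\Lambda_\sigma$ for every face $\sigma\supset F$. The integers $h_\gamma=m(Y_\gamma)$ are less than $n$, so $N_\gamma=2n-h_\gamma>h_\gamma$. Let $\Gamma'$ consist of the faces of $\Gamma$ not containing $F$, and take heights $\omega$ for $\Gamma'$ by induction.

For each mixed $\sigma\in\Gamma$ containing $F$, we apply Lemma \ref{collar} to
$$
Q=\Pi_\sigma,\qquad Q'=m+\Pi_\sigma(N_0,N_1),\qquad(\lambda_j,f_j)=(x_j,m_j)\quad(j\in F).
$$
Condition \eqref{interp} follows from the splitting used in Lemma \ref{core}, now with the two blocks $C=Y_\gamma\cap\sigma$ and with $c_0=c_1=x(C)$. A color which meets $F$ does so at least twice. Hence $\sigma\setminus\{j\}$ is a mixed face of $\Gamma'$, and $\omega$ induces a small triangulation of $G_j=\Pi_{\sigma\setminus\{j\}}$. On $Q'$ use the heights of Lemma \ref{core}, translated by $m$. Their points lie in $\Lambda_\sigma$. By Lemmas \ref{collar} and \ref{core}, every maximal simplex obtained in $\Pi_\sigma$ has $\vol\leq\theta$.

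Use the same $\ell,M',M$ for all these $\sigma$. The resulting heights then agree on common faces and extend $\omega$. Every new point has support containing $F$, so nothing changes over $\Gamma'$. This proves the claim.

Apply the claim to $\Gamma=T$. We have $Q_{a'}\subset(4n+1)Q_a$, and the map $x\mapsto\sum x_vv$ identifies $\Pi_\sigma$ with $(4n+1)\conv(\sigma)\cap Q_{a'}$. For maximal $\sigma$, these polytopes are the domains of linearity of a convex function on $Q_{a'}$, because $T$ is regular. Add a large multiple of that function to the heights of the claim. By (F1) we obtain a regular lattice triangulation of $Q_{a'}$. The image of a maximal simplex $S\subset\Pi_\sigma$ has normalized volume $\vol(S)\Vol(\sigma)$. This is at most $1$ if $\sigma$ is unimodular, and at most $\theta V'$ otherwise.
\end{proof}

\begin{Lemma}\label{twocolor}
The semigroup $S=\Lambda\cap\RR_{\geq0}P$ has a model, with squarefree initial ideal, for every set of integers $c\geq c(n,V)$.
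\end{Lemma}

\begin{proof}
Coning a regular triangulation of $P$ from the origin gives a regular lattice triangulation of $Q_0$ with $\Vol\leq V$. Apply Lemma \ref{step} a total of $r=\lfloor4(n+1)\ln V\rfloor+1$ times. Each step multiplies $2a+1$ by $4n+1$, and $\theta^rV<1$. We obtain a regular unimodular triangulation $T$ of $Q_a$, where $2a+1=(4n+1)^r$.

Let $Z=Q_a\cap\Lambda$, colored by degree, and let $\pi$ send a word to the sum of its letters. Two words with the same image have the same size exactly when they have the same number of letters. So the binomial ideal in the definition of a model is the homogeneous toric ideal of $Q_a\cap\Lambda$. The Stanley--Reisner ideal $J$ of $T$ is an initial ideal of it \cite[Theorem 8.3 and Corollary 8.9]{Stu}. A standard word $w\leq b$ is a face of $T$, and hence has at most $n$ letters of each color.

Since $2a+1\geq4n+1$, we have
$$
c(n,V)=(2a+1)^2\geq n(2a+1)+a(a-1).
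$$
Every integer at least $a(a-1)$ is a nonnegative integer combination of $a$ and $a+1$. For $c\geq c(n,V)$ we can therefore choose $s(c)=(s_0,s_1)$ with $s_0,s_1\geq n$ and $as_0+(a+1)s_1=c$. This gives (M2).

For (M1), let $g\in S$ have degree $as_0+(a+1)s_1$, where now $s_0,s_1\geq0$ are arbitrary, and put $k=s_0+s_1$. Then $g\in kQ_a$. As $T$ is unimodular, $g$ is a sum of $k$ letters. Comparing degrees shows that exactly $s_1$ of them have degree $a+1$.
\end{proof}

Following \cite{OH}, call $K[B]$ \emph{very ample} if it agrees with its normalization in all sufficiently large degrees. The multiplicity of $K[B]$ is the normalized volume of $\conv(B)$ with respect to the lattice $\ZZ B$.

\begin{Theorem}\label{main2}
For $1\leq i\leq d$, let $K[B_i]$ have dimension $n_i$ and multiplicity $V_i$, and suppose that it agrees with its normalization in all degrees at least $g_i$. Assume that every nonzero exponent of $t_i$ in $A$ is at least $\max(g_i,c(n_i,V_i))$. Then $I_{A(B_1,\ldots,B_d)}$ has a squarefree quadratic initial ideal if and only if $I_A$ does.
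\end{Theorem}

\begin{proof}
Put $S_i=\ZZ B_i\cap\RR_{\geq0}B_i$. For $c\in E_i$, the set $S_{i,c}$ consists of the monomials of $K[B_i]$ of degree $c$. Hence $I_{\cal N}=I_{A(B_1,\ldots,B_d)}$, and the ``if'' statement follows from Lemmas \ref{model} and \ref{twocolor}. The converse was proved, without any condition on exponents, in the proof of Theorem \ref{main1}.
\end{proof}

\begin{Corollary}\label{dilation}
If $P$ is a lattice polytope of dimension $n-1$ and normalized volume $V$, then $cP$ has a regular unimodular flag triangulation for every integer $c\geq c(n,V)$.
\end{Corollary}

\begin{proof}
Place $P$ in degree one of $\Lambda=\ZZ^n$, and apply Lemmas \ref{model} and \ref{twocolor} with $A=\{t_1^c\}$. The toric ideal of $cP\cap\Lambda$ has a squarefree quadratic initial ideal. By \cite[Theorem 8.3 and Corollary 8.9]{Stu}, this is the Stanley--Reisner ideal of a regular flag triangulation, unimodular for the affine lattice generated by $cP\cap\Lambda$. By (M1), every lattice point of $kcP$ is a sum of $k$ lattice points of $cP$, for all $k$. So that affine lattice is the full one.
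\end{proof}

\begin{Example}
Very ampleness cannot be omitted from Theorem \ref{main2}. Let $A=\{t_1^c\}$, and suppose that $I_{A(B)}$ has a squarefree initial ideal. Then the $c$th Veronese subring of $K[B]$ is normal. Its monomials generate a group containing all elements of $\ZZ B$ of degree $c$, so $K[B]$ agrees with its normalization in degree $c$. Together with Theorem \ref{main2}, this shows that $K[B]$ is very ample if and only if the toric ideals of all its sufficiently high Veronese subrings have squarefree quadratic initial ideals.
\end{Example}

\end{document}
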